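# The asymptotic exponent of off-diagonal induced Ramsey numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ and $H$ be graphs on $s\le t$ vertices. We prove that $r_{\rm ind}(F,H)\le t^{s+O(s^{8/9})}$, and that $r_{\rm ind}(F,H)\le (t/s)^{(1+o(1))s}$ whenever $s\to\infty$ and $t/s\to\infty$. The best previous bound was $(2t/s)^{Cs}$ for a large constant $C$. The leading constant $1$ in our exponents is optimal, already for complete graphs. The main tool is a transference theorem that turns well-distributed cliques into induced copies of an arbitrary graph. It also gives the diagonal bound $r_{\rm ind}(F,F)\le s^{O(1)}(100/11)^s$.

## 1. Introduction

The induced Ramsey number $r_{\rm ind}(F,H)$ is the least order of a graph $G$ such that every red–blue colouring of $E(G)$ contains a blue induced copy of $F$ or a red induced copy of $H$. The $r$-colour number $r_{\rm ind}(F_1,\dots,F_r)$ is defined in the same way. We write $s=v(F)$ and $t=v(H)$, and assume $2\le s\le t$. Logarithms are natural.

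### Previous results

Kohayakawa, Prömel and Rödl [10] conjectured that $r_{\rm ind}(F,H)$ is polynomial in $t$ for fixed $F$. Andrades, Campos, Filipe and Kats [2] and, independently, Zhong, Kashima and Mao [13] proved this with the bound $t^{O(s^2)}$. Nenadov [11] then proved
$$r_{\rm ind}(F,H)\le (2t/s)^{Cs}\tag{1}$$
for a large absolute constant $C$. Yang [12, Section 5.1] has also announced a bound that is optimal up to a constant factor in the exponent. On the diagonal, Aragão, Campos, Dahia, Filipe and Marciano [3] proved the $r$-colour bound $r^{Crs}$.

Lower bounds come from the ordinary Ramsey number $r(s,t)=r_{\rm ind}(K_s,K_t)$. Bradač [4, Theorems 1.1 and 1.3] proved that
$$r(s,t)\ge c_s\frac{t^{s-1}}{(\log t)^{2s-4}}\quad(s\ge3),\qquad r(s,t)\ge (t/s)^{(1-o(1))s}\quad(s,\ t/s\to\infty).\tag{2}$$
These match the exponent in the Erdős–Szekeres bound [7].

### New results

We show that the constant in the exponent of (1) can be taken to be $1+o(1)$.

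**Theorem 1.** *There is an absolute constant $C$ such that, for all graphs $F,H$ on $2\le s\le t$ vertices and every integer $1\le k\le s^{1/9}$,*
$$r_{\rm ind}(F,H)\le (Ck^2)^s\,(t/s)^{(1+C/k)s}.$$

Let $r^*(s,t)$ be the maximum of $r_{\rm ind}(F,H)$ over all graphs $F$ and $H$ on $s$ and $t$ vertices.

**Corollary 2.**

(a) *For all $2\le s\le t$ we have $r^*(s,t)\le t^{s+O(s^{8/9})}$.*

(b) *If $s\to\infty$ and $t/s\to\infty$, then*
$$r^*(s,t)=(t/s)^{(1+o(1))s}=r(s,t)^{1+o(1)}.$$

*Proof.* For (a), take $k=\lfloor s^{1/9}\rfloor$ and note that $(Ck^2/s)^s$ is bounded. For the upper bound in (b), let $k\to\infty$ sufficiently slowly. The lower bound is (2). ∎

Thus, in this range, requiring the copies to be induced does not change the worst-case exponent asymptotically. The method also gives small explicit bases on the diagonal.

**Theorem 3.** *Let $r,s\ge2$, and let $F_1,\dots,F_r$ be graphs on $s$ vertices. Then*
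$$r_{\rm ind}(F_1,F_2)\le s^{O(1)}(100/11)^s,\qquad r_{\rm ind}(F_1,\dots,F_r)\le (rs)^{O(1)}(2+1/r)^s\,r^{rs}.$$

### Method and credit

Our host graph is the complement of a random graph $D$ whose edge probabilities vary from pair to pair. Section 2 shows that any graph with a suitably robust family of $s$-cliques contains a copy of $F$ whose non-edges lie in $D$. Section 3 chooses the probabilities so that every large vertex set contains a large blow-up of a prescribed pattern. Sections 4 and 5 find the cliques.

Extending a well-spread family of copies one vertex at a time, under a Janson-type condition, is the strategy of [3]. Lemma 5 is in the spirit of the relation between covers and Janson's inequality in [6]. Our extension step uses a new sampling argument in place of containers.

Lemma 7 is a version of the construction of Brown and Rödl [5] and of [10]. Its lexicographic iteration is related to constructions of Alon, Bucić and Sudakov [1]. Nenadov [11] also deletes edges from blow-ups of $H$ at scale-dependent rates, and combines greedy embedding with dependent random choice in a doubling argument.

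## 2. From cliques to induced copies

Let $V$ be a set of $n$ vertices in which each pair $e$ has a *weight* $p_e\in[0,1]$. Let $D$ be the random graph containing each pair $e$ independently with probability $p_e$. Fix an integer $Q$ and numbers $\eta_d$ with
$$Q\ge\max\{100,s,\log n\},\qquad 1/Q\le\eta_1\le\eta_2\le\dots\le1/2.\tag{3}$$
Put
$$\kappa_j=\prod_{d=1}^{j-1}(1+1/\eta_d).$$

For a graph $B$ on $V$, a tuple $x\in V^j$ is a *$B$-clique* if
$$x_rx_{r'}\in B\quad\text{and}\quad p_{x_rx_{r'}}\ge\eta_{r'-r}\qquad\text{for all }r<r'.$$
For a graph $F$ on $[j]$, a tuple $x\in V^j$ is a *copy of $F$ in $(B,D)$* if $x_rx_{r'}\in B$ for every edge $rr'$ of $F$, and $x_rx_{r'}\in D$ for every non-edge. Graphs have no loops, so the entries of a copy are distinct.

**Definition.** A family $\mathcal K\subseteq V^0$ is *good* if it contains the empty tuple. For $j\ge1$, a family $\mathcal K\subseteq V^j$ is *good* if there are an integer $m\ge Q^{40}\kappa_j$ and sets $A,S\subseteq V$, with $|A|\ge m$ and $|S|\le Qm$, such that
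$$\{x\in(S\setminus Z)^{j-1}:(x,v)\in\mathcal K\}\tag{4}$$
is good for every $v\in A$ and every $Z\subseteq V$ with $|Z|\le m$.

By induction, good families are nonempty, and a family containing a good family is good.

**Theorem 4.** *With probability at least $3/4$, the following holds for every graph $B$ on $V$. If the $B$-cliques in $V^s$ form a good family, then every graph $F$ on $[s]$ has a copy in $(B,D)$.*

For the rest of this section, put $q=Q^{-20}$ and $M=Q^6$, and write $F_j=F[\{1,\dots,j\}]$. A *$q$-random* subset contains each element independently with probability $q$.

### 2.1 Sparse systems

Identify a tuple $x\in V^j$ with the set $\{(r,x_r):r\in[j]\}$. A *partial tuple* is a nonempty subset of a tuple in $V^s$. Its *top* is its element with the largest first coordinate. If $y$ has top $(h,u)$, define
$$w(y)=\prod_{(r,u')\in y,\ r<h}\frac{q}{\eta_{h-r}}\le1.$$
A family $\mathcal G$ of partial tuples, each of size at least two, is *$K$-sparse* if
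$$\sum_{y\in\mathcal G\text{ with top }(h,u)}w(y)\le K\kappa_h\qquad\text{for every }(h,u).\tag{5}$$
A tuple *avoids* $\mathcal G$ if it contains no member of $\mathcal G$.

We use Janson's inequality [9] in the following form. Let $\mu$ be a probability measure on $\mathcal H\subseteq V^j$, where $j\ge1$. For a partial tuple $y$, write $\mu(y)=\mu(\{x:y\subseteq x\})$, and set
$$\mathcal E(\mu)=\sum_y\mu(y)^2q^{-|y|}.$$
If $X$ is a $q$-random subset of $[j]\times V$, then
$$\Pr(X\text{ contains no member of }\mathcal H)\le\exp\Big(-\frac1{2\mathcal E(\mu)}\Big).\tag{6}$$
Indeed, apply the usual inequality with each $x$ repeated in proportion to $\mu(x)$, using rational approximation. It gives the bound $\exp(-1/(2\Delta))$, where
$$\Delta=\sum_{x\cap x'\ne\emptyset}\mu(x)\mu(x')q^{-|x\cap x'|}\le\mathcal E(\mu).$$

**Lemma 5.** *Let $1\le j\le s$, $m\ge1$ and $\mathcal H\subseteq V^j$. Suppose that for every $Z\subseteq V$ with $|Z|\le m$ and every $Q^2$-sparse $\mathcal G^*$, some member of $\mathcal H$ has no entry in $Z$ and avoids $\mathcal G^*$. Then a $q$-random subset of $[j]\times V$ contains no member of $\mathcal H$ with probability at most $\exp(-qm/(4Q^2))$.*

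*Proof.* Choose $\mu$ on $\mathcal H$ minimizing $\mathcal E=\mathcal E(\mu)$. By (6), it suffices to show that $\mathcal E<2Q^2/(qm)$. Suppose not.

Moving $\mu$ towards a point mass cannot decrease $\mathcal E$. Differentiating gives
$$\sum_{\emptyset\ne y\subseteq x}\mu(y)q^{-|y|}\ge\mathcal E\qquad\text{for every }x\in\mathcal H.$$
Let $Z$ be the set of vertices $u$ with $\mu(\{(r,u)\})>Q/m$ for some $r$. Then $|Z|\le jm/Q\le m$. If $x\in\mathcal H$ has no entry in $Z$, the singletons contribute at most $Q^2/(qm)$ to the sum above. Hence, with $g(y)=2m\mu(y)q^{1-|y|}$,
$$\sum_{y\subseteq x,\ |y|\ge2}g(y)\ge2Q^2.$$

Form $\mathcal G^*$ by including each partial tuple $y$ of size at least two with no entry in $Z$ independently, with probability $\min\{1,g(y)\}$. Each $x\in\mathcal H$ with no entry in $Z$ avoids $\mathcal G^*$ with probability at most $e^{-2Q^2}$. There are at most $n^s\le e^{Q^2}$ such $x$.

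For $u\notin Z$, let $Y$ be the sum in (5) for $\mathcal G^*$ and $(h,u)$. Then
$$\mathbb EY\le\sum_{y\text{ with top }(h,u)}g(y)w(y)=2m\,\mu(\{(h,u)\})\,\kappa_h\le2Q\kappa_h.$$
Since $Y$ is a sum of independent variables in $[0,1]$, we have $\mathbb Ee^Y\le e^{2\mathbb EY}$. Therefore $\Pr(Y>Q^2\kappa_h)\le e^{-Q^2/2}$. There are at most $e^{2Q}$ pairs $(h,u)$.

So some outcome $\mathcal G^*$ is $Q^2$-sparse and is avoided by no member of $\mathcal H$ that has no entry in $Z$. This contradicts the hypothesis. ∎

### 2.2 The property required of $D$

Let $2\le j\le s$, let $m\ge Q^{40}\kappa_j$ be an integer, and put
$$\ell=Q^{10}\kappa_j,\qquad\lambda=Q^{-17}m.$$
For $\mathcal H\subseteq V^{j-1}$, call a set $X\subseteq[j-1]\times V$ *$\mathcal H$-fragile* if some $L\subseteq X$ with $|L|\le\ell$ meets every member of $\mathcal H$ contained in $X$.

A *$(j,m)$-record* consists of:

- a graph $F$ on $[s]$;
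- sets $U_0,\dots,U_M\subseteq[j-1]\times V$ with $|U_0|\le\lambda$ and $\sum_{i\ge1}|U_i|\le Q^{-10}m$;
- two graphs $B',D'$ on the set $W$ of vertices that appear in some $U_i$;
- a family $\mathcal G'$ of at most $Q^{-7}m\kappa_j$ partial tuples.

A record is a fixed object, which does not depend on $D$. It determines the family $\mathcal H'\subseteq W^{j-1}$ of copies of $F_{j-1}$ in $(B',D')$ that avoid $\mathcal G'$. For $v\in V\setminus W$ and $T\subseteq U_0$, let $E(v,T)$ be the event that
$$T\cup\{(r,u)\in U_i:uv\in D\}\quad\text{is $\mathcal H'$-fragile for every }i\in[M].$$
Call $v$ *unlucky* for the record if, for some $T\subseteq U_0$, the event $E(v,T)$ occurs although $\Pr(E(v,T))\le e^{-2\lambda}$.

**Lemma 6.** *With probability at least $3/4$, for all $j$ and $m$ as above, every $(j,m)$-record has fewer than $m/2$ unlucky vertices.*

*Proof.* Fix a record. Each $v\notin W$ is unlucky with probability at most $2^\lambda e^{-2\lambda}\le e^{-\lambda}$. These events are independent, since the event for $v$ depends only on pairs between $v$ and $W$. So the probability of at least $m/2$ unlucky vertices is at most
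$$(ne^{-\lambda})^{\lceil m/2\rceil}\le\exp(-Q^{-17}m^2/4).$$

We have $|W|\le2Q^{-10}m$. There are fewer than $e^{2Q}$ triples $(i,r,u)$ and fewer than $e^{2Q^2}$ partial tuples. Counting the four ingredients in turn, the logarithm of the number of $(j,m)$-records is at most
$$Q^2+4Q^{-9}m+4Q^{-20}m^2+2Q^{-5}m\kappa_j\le Q^{-19}m^2.$$
The total failure probability is therefore at most $Q\sum_{m\ge Q^{40}}e^{-m}<1/4$. ∎

### 2.3 Proof of Theorem 4

Fix $D$ as in Lemma 6, and fix $B$ and $F$. We prove the following by induction on $j\in[s]$.

> If $\mathcal K\subseteq V^j$ is a good family of $B$-cliques and $\mathcal G$ is $(s-j)Q^2$-sparse, then some copy of $F_j$ in $(B,D)$ avoids $\mathcal G$ and is contained in $\bigcup\mathcal K$.

Here $\bigcup\mathcal K\subseteq[j]\times V$ is the union of the tuples of $\mathcal K$, viewed as sets. The theorem follows from the case $j=s$, $\mathcal G=\emptyset$. For $j=1$, any member of $\mathcal K$ will do.

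Let $j\ge2$, and take $m,A,S$ from the definition of goodness. Put
$$\Omega=\Big(\bigcup\mathcal K\Big)\cap([j-1]\times S),\qquad\text{so that }|\Omega|\le Q^2m.$$
Let $\mathcal H$ be the family of copies of $F_{j-1}$ in $(B,D)$ that lie in $\Omega$ and avoid $\mathcal G$. For $v\in A$, let
$$\mathcal H_v=\{x\in\mathcal H:\ x_rv\in B\text{ and }p_{x_rv}\ge\eta_{j-r}\text{ for all }r<j\}.$$

**Step 1: a random set is rarely $\mathcal H_v$-fragile.** Let $|Z|\le m$ and let $\mathcal G^*$ be $Q^2$-sparse. Apply the induction hypothesis to the family (4) and to $\mathcal G\cup\mathcal G^*$. Each element $(r,x_r)$ of the resulting copy belongs to a tuple of $\mathcal K$ ending in $v$, and has $x_r\in S\setminus Z$. So the copy lies in $\mathcal H_v$, has no entry in $Z$, and avoids $\mathcal G^*$.

Thus Lemma 5 applies to $\mathcal H_v$. A $q$-random set $X\subseteq\Omega$ contains no member of $\mathcal H_v$ with probability at most $e^{-\rho}$, where $\rho=Q^{-22}m/4$.

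For a fixed set $L$, the probability that $L\subseteq X$ and $X\setminus L$ contains no member of $\mathcal H_v$ is at most $(q/(1-q))^{|L|}e^{-\rho}\le e^{-\rho}$. There are at most $e^{2Q\ell}\le e^{\rho/2}$ sets $L$ of size at most $\ell$. Hence
$$\Pr(X\text{ is $\mathcal H_v$-fragile})\le e^{-\rho/2}.\tag{7}$$

**Step 2: sampling a record.** Let $\Omega^+=\{(r,u)\in\Omega:rj\in E(F)\}$ and $\Omega^-=\Omega\setminus\Omega^+$. Make the following choices independently.

- Let $U_0$ be a $q$-random subset of $\Omega^+$.
- For $i\in[M]$, let $U_i$ contain each $(r,u)\in\Omega^-$ with probability $q/\eta_{j-r}\le Q^{-19}$.
- For $i\in[M]$, let $X_i$ retain each $(r,u)\in U_i$ with probability $\eta_{j-r}$.

Then each $U_0\cup X_i$ is a $q$-random subset of $\Omega$. Write $U=(U_0,\dots,U_M)$, and let $W$ be the set of vertices appearing in $U$. Let $\mathcal G'$ consist of the members of $\mathcal G$ contained in $U_0\cup U_i$ for some $i\in[M]$.

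A *slot* is a triple $(i,r,u)$ with $i\ge1$ and $(r,u)\in U_i$. It is *repeated* if another slot has the same vertex $u$.

If $y\in\mathcal G$ has top $(h,u)\in\Omega$, then $h<j$. Since $\eta_d$ is nondecreasing, $\Pr(y\subseteq U_0\cup U_i)\le Q^{-19}w(y)$. As $\mathcal G$ is $Q^3$-sparse, we obtain
$$\mathbb E|U_0|\le Q^{-18}m,\qquad\mathbb E\sum_{i\ge1}|U_i|\le Q^{-11}m,\qquad\mathbb E|\mathcal G'|\le Q^{-8}m\kappa_j.$$
The expected number of repeated slots is at most $|S|(MQ\cdot Q^{-19})^2\le Q^{-23}m$. By Markov's inequality, the following holds with probability at least $1-4/Q$:

(R) $(F,U,B[W],D[W],\mathcal G')$ is a $(j,m)$-record, and at most $\lambda$ slots are repeated.

For each $v\in A$, each of the next three properties of $U$ fails with probability at most $1/Q$.

(i) $v\notin W$.

(ii) At most $\ell$ members $y\in\mathcal G$ with top $(j,v)$ satisfy $y\setminus\{(j,v)\}\subseteq U_0\cup U_i$ for some $i\in[M]$.

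(iii) $\Pr(U_0\cup X_i\text{ is $\mathcal H_v$-fragile for all }i\in[M]\mid U)\le e^{-3\lambda}$.

Indeed, (i) fails with probability at most $(M+1)Q^{-18}$. The count in (ii) has expectation at most $MQ^3\kappa_j=\ell/Q$. For (iii), inequality (7) shows that, except with probability $e^{-\rho/4}$,
$$\Pr(U_0\cup X_1\text{ is $\mathcal H_v$-fragile}\mid U_0)\le e^{-\rho/4}.$$
Given such a $U_0$, the $M$ fragility events are independent, so the left side of (iii) has conditional expectation at most $e^{-M\rho/4}$. It therefore exceeds $e^{-M\rho/8}$ with probability at most $e^{-M\rho/8}$. Finally, $M\rho/8=Q\lambda/32\ge3\lambda$ and $e^{-\rho/4}+e^{-M\rho/8}\le1/Q$.

With probability at least $1-6/Q$, at least half of the vertices of $A$ satisfy (i)–(iii). Fix $U$ for which this and (R) hold. By Lemma 6, some $v\in A$ satisfies (i)–(iii) and is not unlucky for the record in (R). Note that the family $\mathcal H'$ of this record has exactly the same members as $\mathcal H$ inside each $U_0\cup U_i$.

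**Step 3: extending by $v$.** Put $T=\{(r,u)\in U_0:uv\in B\}$. We bound the probability of $E(v,T)$ for a fresh copy $\widetilde D$ of the random graph, keeping the record fixed.

Condition the sets $X_i$ on retaining no repeated slot. This event has probability at least $2^{-\lambda}$. So, by (iii), all the sets $U_0\cup X_i$ are $\mathcal H_v$-fragile with conditional probability at most $e^{-2\lambda}$.

The other slots have distinct vertices. We can therefore couple the conditioned sets $X_i$ with $\widetilde D$ so that
$$(r,u)\in X_i\ \text{ and }\ p_{uv}\ge\eta_{j-r}\quad\Longrightarrow\quad uv\in\widetilde D.$$
Under this coupling, every member of $\mathcal H_v$ inside $U_0\cup X_i$ is a member of $\mathcal H'$ inside $T\cup\{(r,u)\in U_i:uv\in\widetilde D\}$. If the latter set is $\mathcal H'$-fragile, then the former is $\mathcal H_v$-fragile. Hence $\Pr(E(v,T))\le e^{-2\lambda}$.

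As $v$ is not unlucky, $E(v,T)$ does not occur for our graph $D$. Thus, for some $i$, the set
$$Y=T\cup\{(r,u)\in U_i:uv\in D\}$$
is not $\mathcal H$-fragile. For each $y$ counted in (ii), choose one element of the nonempty set $y\setminus\{(j,v)\}$. At most $\ell$ elements are chosen, so some $x\in\mathcal H$ inside $Y$ contains none of them.

We have $x_rv\in B$ when $rj\in E(F)$, and $x_rv\in D$ otherwise. So $(x,v)$ is a copy of $F_j$. It avoids $\mathcal G$ and is contained in $\bigcup\mathcal K$. This completes the induction. ∎

## 3. Blow-ups in every large set

In this section $\Sigma$ is a set of size $\sigma\ge2$, and each pair $\tau\tau'$ in $\Sigma$ has a weight $\pi(\tau\tau')\in[0,1]$.

**Lemma 7.** *Let $0<\beta\le1$. There is a set $\Gamma$ with weighted pairs, of size $N$ with $1/\beta\le N\le(32\sigma^2/\beta)^2$, that has the following property. For any sets $E_\tau\subseteq\Gamma$ $(\tau\in\Sigma)$ of size at least $\beta N$, there are distinct points $e_\tau\in E_\tau$ such that each pair $e_\tau e_{\tau'}$ has weight $\pi(\tau\tau')$.*

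*Proof.* Let $f$ be a power of two with $16\sigma^2/\beta\le f\le32\sigma^2/\beta$, and let $\Gamma=\mathbb F_f^2$. On each affine line, label the points independently and uniformly by elements of $\Sigma$, independently for different lines. A pair of points receives the weight of its two labels on the line through it, or weight $1$ if these labels agree.

Fix the sets $E_\tau$. A uniformly random line contains a given point with probability $1/f$, and two given points with probability less than $1/f^2$. So the size of its intersection with $E_\tau$ has mean at least $16\sigma^2$ and variance at most its mean. By Chebyshev's inequality, this size is below $8\sigma^2$ with probability at most $1/(4\sigma^2)$. Hence at least $f^2/2$ lines meet every $E_\tau$ in at least $8\sigma^2$ points.

On such a line, the probability that some $E_\tau$ has no point labelled $\tau$ is at most $\sigma e^{-8\sigma}\le e^{-7\sigma}$. All these lines fail with probability at most $e^{-7\sigma f^2/2}$. A union bound over the at most $2^{\sigma f^2}$ choices of the sets finishes the proof. ∎

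**Lemma 8.** *Let $g\ge1$ be an integer, let $n\le\sigma^{g^3}$, and put $P=\sigma^{30g^2}$. The pairs of an $n$-element set $V$ can be weighted so that every $S\subseteq V$ with $|S|\ge P$ contains disjoint sets $V_\tau$ $(\tau\in\Sigma)$, each of size at least $|S|/P$, with weight $\pi(\tau\tau')$ on all pairs between $V_\tau$ and $V_{\tau'}$.*

*Proof.* Take $\Gamma$ and $N$ from Lemma 7 with $\beta=\sigma^{-g^2}/4$. Identify $V$ with a set of words of length $g^2$ over an alphabet of size $\sigma^g$. There are maps $\phi_1,\dots,\phi_{g^2}:V\to\Gamma$ such that:

(∗) no set $T$ of $N$ vertices has $|\phi_i(T)|\le\beta N$ for $g$ different indices $i$.

Indeed, independent uniformly random maps violate (∗) with probability at most
$$2^{g^2}n^N(2^N\beta^N)^g\le2^{g^2-gN}<1.$$
If the words $u,v$ first differ in position $i$, give $uv$ the weight of $\phi_i(u)\phi_i(v)$, or weight $1$ if these two points coincide.

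Given $S$, we construct nested sets $S=S_0\supseteq S_1\supseteq\cdots$ such that the words in $S_i$ agree in their first $i$ letters. Split $S_{i-1}$ into *cells* according to the $i$th letter. A cell is *large* if its size is at least $|S_{i-1}|/(2\sigma^g)$. Large cells cover at least half of $S_{i-1}$. A point of $\Gamma$ is *heavy* for a cell $J$ if it has at least $|J|/(2N)$ preimages in $J$ under $\phi_i$. At least half of $J$ maps to heavy points. Apply the first of the following cases that holds.

(a) *There are fewer than $\sigma$ large cells.* Let $S_i$ be a largest cell. Then $|S_i|\ge|S_{i-1}|/(2\sigma)$.

(b) *Some large cell has fewer than $\beta N$ heavy points.* Let $S_i$ be the part of this cell that maps to them. Then $|S_i|\ge|S_{i-1}|/(4\sigma^g)$ and $|\phi_i(S_i)|\le\beta N$.

(c) *There are distinct large cells $J_\tau$ $(\tau\in\Sigma)$, each with at least $\beta N$ heavy points.* Apply Lemma 7 to their sets of heavy points, put $V_\tau=J_\tau\cap\phi_i^{-1}(e_\tau)$, and stop.

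Let $P_0=(2\sigma)^{g^2}(4\sigma^g)^g\le\sigma^{5g^2}$. Since $N\le\sigma^{20g^2}$, we have $4\sigma^gNP_0\le P$. As long as (b) has occurred at most $g$ times, $|S_i|\ge|S|/P_0\ge N$. By (∗), case (b) therefore cannot occur $g$ times.

The process cannot produce $S_{g^2}$, since that set would contain at most one word. So it stops in case (c). The sets $V_\tau$ then have the required weights, and each has size at least $|S|/(4\sigma^gNP_0)\ge|S|/P$. ∎

## 4. Proof of Theorem 1

### 4.1 Parameters

Let $a$ be the largest power of two with $a\le s/k^2$, and let $z=\lceil s/a\rceil\le2k^2$. Add isolated vertices to $F$ so that it has $za\le s+a$ vertices. Put
$$\eta_d=\frac{\min\{d,a\}}{6t},\qquad\eta=\eta_a,\qquad g=\lceil C_0s^{1/3}\rceil,\qquad P=t^{60g^2},\qquad P_b=te^bP,$$
where $C_0$ is an absolute constant chosen below. For powers of two up to $a$, define
$$R_1=1,\qquad R_{2b}=4P_{2b}\,\eta_{2b}^{-10b}R_b^{11/10}.$$
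Finally, put $R=R_a$ and
$$L=2P_a(4R)^{1/k}\eta^{-a},\qquad Q=\lceil16aRP_a\eta^{-ka}\rceil,\qquad n=\lceil Q^{42}L^z\rceil.$$

We first check that $n$ is small enough. Write $\Lambda=\log(1/\eta)$, so that $1<\Lambda\le\log(12k^2t/s)$. Since $11/10<2^{1/7}$, the recurrence gives
$$\log R=O\Big(\sum_{0\le i<\log_2a}2^{i/7}\big(\log P+2^{-i}a(\Lambda+i)\big)\Big)=O\big(a\Lambda+a^{1/7}\log P\big).$$
Consequently,
$$\log n\le(s+a)\Lambda+O\big(s+ka\Lambda+(k^2+ka^{1/7})\log P\big).$$
We have $ka\le s/k$, $k^2\le s^{2/9}$ and $ka^{1/7}\le k^{5/7}s^{1/7}\le s^{2/9}$. Thus
$$\log n\le s\Lambda+O\big(s+s\Lambda/k+s^{2/9}g^2\log t\big),\tag{8}$$
with an implied constant independent of $C_0$.

As $\Lambda\le\log(6t)$, the right side of (8) is $O((s+s^{2/9}g^2)\log t)$. So we may fix $C_0$ such that $n\le t^{2g^3}$. The last term in (8) is then of order
$$s^{8/9}\log t\le(s/k)\log(t/s)+O(s).$$
It follows that
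$$\log n\le s\log(k^2t/s)+O\big(s+(s/k)\log(t/s)\big),$$
which is the bound in Theorem 1. It remains to prove $r_{\rm ind}(F,H)\le n$. Since $Q\ge P$, condition (3) holds with $za$ in place of $s$.

### 4.2 The host graph

Let $V(H)=[t]$ and $\Sigma=[t]^2$. Give the pair $\{(b,i),(b,i')\}$ weight $\eta_b$ when $ii'\in E(H)$, and give all other pairs of $\Sigma$ weight $1$. Lemma 8 provides weights $p_e$ on an $n$-element set $V$.

Choose an outcome $D$ that contains all pairs of weight $1$, satisfies Theorem 4 with $za$ in place of $s$, and has the following property.

(D) If $X,X'$ are disjoint sets of size at least $Q^3$, and all pairs between them have the same weight $p\ge1/Q$, then $e_D(X,X')\le2p|X||X'|$.

Such an outcome exists. By Chernoff's inequality, a given pair $X,X'$ violates (D) with probability at most
$$e^{-|X||X'|/(3Q)}\le e^{-Q^2(|X|+|X'|)/6}.$$
There are at most $e^{Q(|X|+|X'|)}$ pairs with given sizes, so (D) fails with probability less than $1/4$.

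Let $G$ be the complement of $D$. Fix a colouring of $G$ with no red induced copy of $H$, and let $B$ be the blue graph. A copy of $F$ in $(B,D)$ is a blue induced copy in $G$. So it suffices to show that the $B$-cliques in $V^{za}$ form a good family.

**Lemma 9.** *Let $1\le b\le a$. Every $S\subseteq V$ with $|S|\ge P_bQ^3$ contains disjoint sets $X,X'$ of size at least $|S|/P_b$ such that all pairs between them have weight $\eta_b$ and $e_B(X,X')\ge\eta_b|X||X'|$.*

*Proof.* Take the sets $V_{(b,1)},\dots,V_{(b,t)}\subseteq S$ from Lemma 8 as initial candidate sets for the vertices of $H$. Embed $1,\dots,t$ in order. For vertex $i$, seek a candidate that is joined in red to at least a $(1-3\eta_b)$-fraction of the candidate set of each later neighbour of $i$. Then restrict those candidate sets to its red neighbourhood. Since $(1-3\eta_b)^t\ge e^{-b}$, all candidate sets keep size at least $|S|/(e^bP)$.

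Non-edges of $H$ correspond to pairs of weight $1$, so a completed embedding would be a red induced copy. Hence the process fails at some $i$. At least a $1/t$-fraction of the candidates for $i$ fail for the same later neighbour $i'$. Let $X$ be the set of these candidates, and let $X'$ be the candidate set of $i'$.

Both sets have size at least $|S|/P_b$, and the red density between them is below $1-3\eta_b$. By (D), the blue density is at least $\eta_b$. ∎

### 4.3 Branching families

Let $w>0$. A family $\mathcal B\subseteq V^0$ is *$w$-branching* if it is nonempty. For $b\ge1$, a family $\mathcal B\subseteq V^b$ is *$w$-branching* if $\{x:(x,v)\in\mathcal B\}$ is $w$-branching for at least $w$ vertices $v$. The property is preserved by enlarging the family or decreasing $w$. Induction on $b$ gives the following facts.

(B1) A $w$-branching family in $V^b$ has at least $w^b$ members.

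(B2) If $\mathcal B_1\cup\mathcal B_2$ is $2w$-branching, then $\mathcal B_1$ or $\mathcal B_2$ is $w$-branching.

(B3) If $\mathcal B\subseteq V^b$ is $w$-branching and $\mathcal B^y\subseteq V^{b'}$ is $w$-branching for each $y\in\mathcal B$, then $\{(x,y):y\in\mathcal B,\ x\in\mathcal B^y\}$ is $w$-branching.

The next lemma is a form of dependent random choice; see [8].

**Lemma 10.** *Let $X,X'$ be disjoint sets with blue density at least $\alpha>0$ between them. Let $b,h\ge1$ be integers and let $K\ge1$. Suppose that for every $A\subseteq X$ with $|A|\ge\alpha^h|X|/2$, the $B$-cliques in $A^b$ are $(|A|/K)$-branching. Then the $B$-cliques in $X^b$ that have at least*
$$(4K)^{-b/h}\alpha^b|X'|$$
*common blue neighbours in $X'$ form an $(\alpha^h|X|/(4K))$-branching family.*

*Proof.* Call a tuple in $X^b$ *bad* if it has fewer common blue neighbours than stated. Choose $h$ vertices of $X'$ independently and uniformly. Let $A$ be their common blue neighbourhood in $X$, and let $Y$ be the number of bad tuples in $A^b$.

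Put $\mu=\alpha^h|X|$. By convexity, $\mathbb E|A|^b\ge\mu^b$. Also $\mathbb EY\le(4K)^{-b}\mu^b$. So some outcome satisfies
$$|A|^b-(2K)^bY\ge(1-2^{-b})\mu^b\ge(\mu/2)^b.$$
Then $|A|\ge\mu/2$ and $Y<(|A|/(2K))^b$. By (B1), the bad $B$-cliques in $A^b$ are not $(|A|/(2K))$-branching. By (B2), the remaining ones are. ∎

**Lemma 11.** *Let $b\le a$ be a power of two. If $|S|\ge R_bQ^3$, then the $B$-cliques in $S^b$ are $(|S|/R_b)$-branching.*

*Proof.* The case $b=1$ is trivial. To pass from $b$ to $2b$, let $w=|S|/R_{2b}\ge Q^3$. Take $X,X'$ from Lemma 9 with parameter $2b$.

Apply Lemma 10 with $\alpha=\eta_{2b}$, $h=10b$ and $K=R_b$. Its hypothesis holds by induction, because $\alpha^h|X|/2\ge R_bw$. By the definition of $R_{2b}$, we obtain a $w$-branching family of $B$-cliques $y\in X^b$, each with at least
$$(4R_b)^{-1/10}\eta_{2b}^{\,b}\,|S|/P_{2b}\ge R_bw$$
common blue neighbours in $X'$. By induction, the $B$-cliques $x$ of length $b$ in each such neighbourhood are $w$-branching.

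All pairs between $X$ and $X'$ have weight $\eta_{2b}$, so each $(x,y)$ is a $B$-clique. Now apply (B3). ∎

### 4.4 The good family

Lemma 11 loses a constant factor in the exponent, but we use it only for blocks of length $a$. Passing from one block to the next costs the factor $L$, whose main term is $\eta^{-a}$.

**Lemma 12.** *For $0\le i\le z$ and every $S\subseteq V$ with $|S|\ge Q^{42}L^i$, the $B$-cliques in $S^{ia}$ form a good family.*

*Proof.* We use induction on $i$; the case $i=0$ is trivial. Let $i\ge1$, and take $X,X'\subseteq S$ from Lemma 9 with $b=a$.

Apply Lemma 10 with $\alpha=\eta$, $b=a$, $h=ka$ and $K=R$. Its hypothesis follows from Lemma 11, since $\eta^{ka}|X|/2\ge R|S|/Q\ge RQ^3$. We obtain a $w$-branching family $\mathcal B\subseteq X^a$ of $B$-cliques, with $w=4a|S|/Q$. Each member of $\mathcal B$ has at least $2|S|/L$ common blue neighbours in $X'$.

Let $m=\lceil|S|/Q\rceil\le2|S|/Q$. Since $Q\ge2aL$,
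$$am\le w\qquad\text{and}\qquad am\le|S|/L.\tag{9}$$
Moreover, $Q\ge e^a$ and $L\ge(e/\eta)^a$. So for $j\le ia$,
$$\kappa_j\le(2/\eta)^{ia}\,\frac{a^a}{a!}\le QL^i,\qquad\text{and hence}\qquad m\ge Q^{40}\kappa_j.\tag{10}$$

For $0\le c\le a$, call $y\in X^{a-c}$ *live* if $\{x\in X^c:(x,y)\in\mathcal B\}$ is $w$-branching. We show by induction on $c$ that, for every live $y\in X^{a-c}$ and every $Z$ with $|Z|\le(a-c)m$, the family
$$\mathcal K(y,Z)=\{x\in(S\setminus Z)^{(i-1)a+c}:(x,y)\text{ is a $B$-clique}\}$$
is good. The case $c=a$ is the lemma.

If $c=0$, then $y\in\mathcal B$. By (9), its common blue neighbourhood in $X'\setminus Z$ has size at least $|S|/L\ge Q^{42}L^{i-1}$. By the induction on $i$, the $B$-cliques of length $(i-1)a$ in this set form a good family. They all belong to $\mathcal K(y,Z)$, since pairs between $X$ and $X'$ have weight $\eta=\max_d\eta_d$.

If $c\ge1$, let $A$ be the set of $v\in X\setminus Z$ for which $(v,y)$ is live. By (9), $|A|\ge w-(a-1)m\ge m$. For $v\in A$ and $|Z'|\le m$, the tuples $x$ with entries in $S\setminus Z'$ and $(x,v)\in\mathcal K(y,Z)$ form exactly the family $\mathcal K((v,y),Z\cup Z')$. This family is good by the induction on $c$. Together with (10) and $|S|\le Qm$, this shows that $\mathcal K(y,Z)$ is good. ∎

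Lemma 12 with $i=z$ and $S=V$, followed by Theorem 4, gives a blue induced copy of $F$. This proves Theorem 1. ∎

## 5. Proof of Theorem 3

Let $\eta=1/(2r)$ and $\xi=1+1/\eta=2r+1$. Define $\zeta$ and $\gamma$ by
$$\frac1\xi+\frac{r-1}{\zeta}=1-\eta,\qquad\gamma=\xi\zeta^{r-1}.$$
Then $1<\zeta<r$, so $\gamma<(2+1/r)r^r$. For $r=2$ we have $\zeta=20/11$ and $\gamma=100/11$. It therefore suffices to prove the bound $(rs)^{O(1)}\gamma^s$.

Put $\varepsilon=1/(rs)$ and $Q=1000r^2s$. For $\mathbf j\in\{0,\dots,s\}^r$ with coordinate sum $|\mathbf j|$, define
$$N(\mathbf j)=Q^{41}(1+\varepsilon)^{|\mathbf j|}\sum_{c=1}^r\xi^{j_c}\zeta^{|\mathbf j|-j_c}.$$
Write $\mathbf e_c$ for the $c$th unit vector. If all coordinates of $\mathbf j$ are positive, then
$$\sum_{c=1}^rN(\mathbf j-\mathbf e_c)=\frac{1-\eta}{1+\varepsilon}N(\mathbf j)\le\Big(1-\eta-\frac{3\varepsilon}8\Big)N(\mathbf j).\tag{11}$$
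Let $n=\lceil N(s,\dots,s)\rceil\le3rQ^{41}\gamma^s$. Then $\log n\le Q$.

Give every pair of an $n$-element set weight $\eta$, and set $\eta_d=\eta$ for all $d$. Thus $\kappa_j=\xi^{j-1}$, and $B$-cliques are simply ordered cliques of $B$. Choose $D$ satisfying Theorem 4 such that
$$e(D[S])\le\Big(\eta+\frac{\varepsilon}{16}\Big)\binom{|S|}2\qquad\text{whenever }|S|\ge Q^{41}.$$
This is possible by a union bound. Hoeffding's inequality bounds the failure probability for $S$ by $\exp\big(-2Q^{-2}\binom{|S|}2\big)$, and there are at most $e^{Q|S|}$ sets of that size.

Let $G$ be the complement of $D$, and fix an $r$-colouring of its edges.

**Claim.** *If $|S|\ge N(\mathbf j)$, then for some colour $c$ the ordered $j_c$-cliques of colour $c$ in $S$ form a good family.*

We use induction on $|\mathbf j|$. The claim is trivial if some $j_c=0$. Otherwise put $m=\lceil|S|/Q\rceil$. Then $rm\le\varepsilon|S|/8$, and $m\ge Q^{40}\kappa_{j_c}$ for every $c$.

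The average degree of $G[S]$ is at least $(1-\eta-\varepsilon/8)|S|$. So at least $\varepsilon|S|/8\ge rm$ vertices have degree in $G[S]$ at least
$$\Big(1-\eta-\frac\varepsilon4\Big)|S|\ge\sum_{c=1}^r\big(N(\mathbf j-\mathbf e_c)+m\big),$$
where we used (11). Hence there are a colour $c$ and a set $A\subseteq S$ of $m$ vertices, each with at least $N(\mathbf j-\mathbf e_c)+m$ neighbours of colour $c$ in $S$.

For $v\in A$ and $|Z|\le m$, apply the induction hypothesis to the colour-$c$ neighbourhood of $v$ in $S\setminus Z$. If this ever yields a colour $c'\ne c$, then the $j_{c'}$-cliques of colour $c'$ in $S$ contain a good family, and we are done. Otherwise it always yields a good family of $(j_c-1)$-cliques of colour $c$. Then $m,A,S$ witness that the $j_c$-cliques of colour $c$ in $S$ form a good family. This proves the claim.

Taking $\mathbf j=(s,\dots,s)$ and applying Theorem 4 gives an induced copy of $F_c$ in colour $c$, for some $c$. ∎

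## 6. Remaining questions

We do not expect the term $s^{8/9}$ to be optimal, and it would be interesting to know whether $r^*(s,t)\le t^{s+O(1)}$. When $t/s$ is bounded, our results do not determine $\log r^*(s,t)$ asymptotically. In particular, we do not know whether $100/11$ can be replaced by the Erdős–Szekeres base $4$.

## References

1. N. Alon, M. Bucić and B. Sudakov, *Large cliques and independent sets all over the place*, arXiv:2004.04718.
2. B. Andrades, M. Campos, R. Filipe and A. Kats, *Off-diagonal induced Ramsey numbers*, arXiv:2611.06886.
3. L. Aragão, M. Campos, G. Dahia, R. Filipe and J. P. Marciano, *An exponential upper bound for induced Ramsey numbers*, arXiv:2509.22629.
4. D. Bradač, *Off-diagonal Ramsey numbers*, arXiv:2605.28793.
5. J. I. Brown and V. Rödl, *A Ramsey type problem concerning vertex colourings*, J. Combin. Theory Ser. B 52 (1991).
6. M. Campos and W. Samotij, *Towards an optimal hypergraph container lemma*, arXiv preprint, 2024.
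7. P. Erdős and G. Szekeres, *A combinatorial problem in geometry*, Compositio Math. 2 (1935).
8. J. Fox and B. Sudakov, *Dependent random choice*, Random Structures Algorithms 38 (2011).
9. S. Janson, *Poisson approximation for large deviations*, Random Structures Algorithms 1 (1990).
10. Y. Kohayakawa, H. J. Prömel and V. Rödl, *Induced Ramsey numbers*, Combinatorica 18 (1998).
11. R. Nenadov, *Erdős–Szekeres bound for induced Ramsey numbers*, arXiv:2611.36811.
12. T. Yang, *Hypergraph containers with deferred constraints*, arXiv:2611.39808.
13. C. Zhong, M. Kashima and Y. Mao, *A solution to the Kohayakawa–Prömel–Rödl conjecture*, arXiv:2610.27478.
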